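\documentclass[10pt,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{notation}[lemma]{Notation}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\sH}{{\mathsf H}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\g}{{\mathfrak g}}
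\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Orthogonal periods of Iwahori-spherical representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Aizenbud and Gourevitch proved that $(GL(V),O(V))$ is a Gelfand pair over $\C$. Over a $p$-adic field it is not one in general, and the problem becomes to compute the multiplicities.

We solve this problem, and its $\Ext$ version, for all irreducible Iwahori-spherical representations, in every rank and every residual characteristic. The multiplicities are summed over the quadratic spaces $V$ of a given dimension. The main theorem matches the Schwartz space of non-degenerate quadratic forms with the tensor square of an explicit semisimple complex on the space of Langlands parameters. As applications, every rigid Iwahori-spherical representation has an orthogonal period, while an explicit Iwahori-spherical representation of $GL_{81}$ has none.
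\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Aizenbud and Gourevitch \cite{AG} proved that the symmetric pair $(GL(V),O(V))$ is tame over every local field of characteristic zero, and deduced multiplicity one over $\C$. The complex case has since been settled for all connected symmetric pairs \cite{LXY,Ge}. Over a $p$-adic field $F$ the pair $(GL(V),O(V))$ has large multiplicities. So for an irreducible representation $\pi$ of $GL_n(F)$ one wants to know the numbers
$$m^i(\pi):=\sum_V \dim \Ext^i_{O(V)}(\pi,\C),$$
where $V$ runs over the isometry classes of $n$-dimensional quadratic spaces. We call $\pi$ \emph{distinguished} if $m^0(\pi)\neq 0$.

Here we compute these numbers for every $\pi$ that has an Iwahori-fixed vector. Such representations $L(\m)$ are indexed by multisegments $\m$. So are the orbits on the space of Langlands parameters, and their intersection complexes $\cI_\m$. We define explicit numbers $d(\n)\geq 0$ and prove that
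$$m^i(L(\m))=\sum_{\n,\n'} d(\n)\,d(\n')\,c^i(\n,\n';\m),$$
where $c^i(\n,\n';\m)$ counts the occurrences of $\cI_\m$ in weight $-i$ in $\cI_\n\otimes\cI_{\n'}$. The field enters only through the order of $F^\times/F^{\times2}$. The formula comes from a description of the Hecke module of Iwahori-invariant Schwartz functions on the space of quadratic forms, at every central character.

The formula has two explicit consequences. First, all rigid representations, such as the ladder representations, are distinguished. Second, some Iwahori-spherical representations are not distinguished. Jacquet \cite{Jac} conjectured that orthogonal periods of cusp forms detect lifts from the metaplectic double cover. Locally the obstruction to being a lift is a parity condition, and it is vacuous for unramified characters. Thus the analogue of this criterion fails for non-generic representations.

Orthogonal periods of supercuspidal representations were studied in \cite{HL,Zou}, and those of induced representations in general position in \cite{Sak,CC}. Spherical functions on quadratic forms were studied in \cite{Hir}. For the pair $(GL(V),U(V))$, the multiplicities of generic representations were found in \cite{FLO,BP}. The idea that a spherical variety corresponds to a sheaf on the dual side is taken from \cite{BZSV}. That theory excludes spherical roots of type $N$, and all the roots of $GL_n/O_n$ are of this type.

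Our proof rests on the observation that the functional equations of the open orbit periods split into two commuting halves. Each half defines a projective Hecke module, that is, a semisimple complex. Multiplying the halves corresponds to tensoring the complexes. The halves are modelled on the scattering matrices of metaplectic Whittaker functionals \cite{KP,BBB,GGK}, whose link with symmetric matrices is suggested by \cite{Jac,Off}. We use no results on covering groups.

We do not treat the other Bernstein components. Our explicit sufficient and necessary conditions for distinction do not coincide, so in general the answer is the sheaf-theoretic formula above.

\subsection{Structure of the paper} $ $\\
Section \ref{Prel} recalls multisegments, the affine Hecke algebra and its realization as an $\Ext$ algebra.

Section \ref{Main} states the theorems and reduces them to the statements proved later.

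Section \ref{Prod} defines a product of Hecke modules and identifies it with the tensor product of sheaves.

Section \ref{Harm} contains the harmonic analysis on the space of quadratic forms.

Section \ref{Comp} derives the multiplicity formula and its two applications.

\section{Preliminaries and notations} \label{Prel}

\begin{itemize}
\item $F$ is a finite extension of $\Q_p$, for any prime $p$. Its ring of integers is $\mathcal O$, its residue field has $q$ elements, and $\nu:=|\cdot|$.
\item $\cQ:=F^\times/F^{\times2}$ and $N:=|\cQ|\geq4$. The Hilbert symbol is denoted by $(\cdot,\cdot)$.
\item $\psi$ is a character of $F$ with conductor $\mathcal O$, and $\mathcal O$ has volume $1$.
\item $G:=GL_n(F)$. The upper triangular Borel subgroup is $B=TU$, and $I$ is the standard Iwahori subgroup. Parabolic induction $\times$ and Jacquet modules are normalized.
\item $X=X_n$ is the set of invertible symmetric matrices, with the action $g\cdot x=gxg^t$. We put $S(X):=C_c^\infty(X)$.
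\end{itemize}

By Shapiro's lemma $m^i(\Pi)=\dim\Ext^i_G(S(X),\widetilde\Pi)$ for every $\Pi$ of finite length. The automorphism $g\mapsto (g^t)^{-1}$ preserves the isomorphism class of $S(X)$ and takes an irreducible $\pi$ to $\widetilde\pi$. Hence for irreducible $\pi$ we also have $m^i(\pi)=\dim\Ext^i_G(S(X),\pi)$.

\subsection{Multisegments} $ $\\
We write unramified characters as $\nu^a$ with $0\leq\operatorname{Im}a<2\pi/\log q$. A \textbf{segment} is a set $\Delta=[a,b]=\{a,a+1,\dots,b\}$ of such numbers. It defines a twisted Steinberg representation $\St(\Delta)\subset\nu^b\times\dots\times\nu^a$.

\begin{notation}
Let $\m=\Delta_1+\dots+\Delta_r$ be a multisegment. Order it so that the real parts of the initial points of the $\Delta_j$ are non-decreasing. Put
$$\nabla(\m):=\St(\Delta_1)\times\dots\times\St(\Delta_r).$$
The product in the reverse order is the \textbf{standard module} of $\m$. We denote by $\ba(\m)$ the sequence that lists $\Delta_1,\dots,\Delta_r$ one after another, each in decreasing order. An index $i$ is \textbf{internal} if the positions $i$ and $i+1$ of $\ba(\m)$ come from the same $\Delta_j$.
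\end{notation}

\begin{proposition} \label{Zel} $ $\\
(i) The socle $L(\m)$ of $\nabla(\m)$ is irreducible. The other constituents are of the form $L(\n)$ with $\n>\m$ in the Zelevinsky order. The $L(\m)$ are all the irreducible Iwahori-spherical representations.\\
(ii) Their Grothendieck ring is the polynomial ring in the $\St(\Delta)$. The representation $L(\m+\n)$ occurs in $L(\m)\times L(\n)$.\\
(iii) There is a unique irreducible generic representation $L_{gen}$ with the same cuspidal support as $L(\m)$. It is the cosocle of $\nabla(\m)$ and the socle of the standard module.
\end{proposition}

See \cite{Zel} for (i) and (ii), and \cite{JS} for (iii).

\begin{definition}
Put $u_{-1}=0$, $u_0=1$ and $u_{k+1}=\sqrt N\,u_k-u_{k-1}$. Let $d$ be the ring homomorphism from the Grothendieck ring to $\mathbb R$ with $d(\St(\Delta))=u_{|\Delta|}$. We write $d(\m):=d(L(\m))$ and $u(\m):=\prod_j u_{|\Delta_j|}$.
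\end{definition}

For odd $p$ we have $N=4$ and $u_k=k+1$. In general $u_k$ is an integer for even $k$, and an integer times $\sqrt N$ for odd $k$. So $d(\n)d(\n')$ is an integer whenever $\n$ and $\n'$ have the same total length.

\begin{lemma} \label{dPos}
We have $d(\m)\geq0$, and the set of $\m$ with $d(\m)\neq0$ does not depend on $N$.
\end{lemma}

\begin{proof}
Restriction of $\pi^I$ to the finite Hecke algebra is a ring homomorphism to the ring of symmetric functions. It takes $\St(\Delta)$ to $e_{|\Delta|}$. Write $\sqrt N=\alpha+\alpha^{-1}$ with $\alpha\geq1$, so that $u_k=h_k(\alpha,\alpha^{-1})$. Then $d$ is the composition of this restriction with $s_\mu\mapsto s_{\mu^t}(\alpha,\alpha^{-1})$. This value is positive if $\mu$ has at most two columns, and zero otherwise.
\end{proof}

\subsection{The affine Hecke algebra} $ $\\
For a smooth representation $\Pi$ we identify $\Pi^I$ with the $T(\mathcal O)$-invariants in its Jacquet module with respect to $B$. Jacquet functors then correspond to restriction to the Hecke algebras of Levi subgroups \cite[\S7]{BK}. The lattice $T/T(\mathcal O)$ gives operators $z_1,\dots,z_n$, and $z_i$ acts on $\nu^a:=\nu^{a_1}\otimes\dots\otimes\nu^{a_n}$ by $q^{-a_i}$.

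In Bernstein's presentation \cite{Lus}, the Iwahori--Hecke algebra is the subalgebra of $\C(z)\rtimes S_n$ generated by $\C[z^{\pm1}]$ and the elements
$$D_i=T_i+1=c_i\,(1-s_i),\qquad c_i:=\frac{qz_i-z_{i+1}}{z_i-z_{i+1}}.$$
Here $D_i$ acts by $0$ on Steinberg representations and by $q+1$ on spherical vectors.

\begin{notation}
Fix a character of the center, that is, a multiset $\lambda$ of $n$ exponents.
\begin{itemize}
\item $\cH\supset R\supset Z$ are the completions at $\lambda$ of the Hecke algebra, of $\C[z^{\pm1}]$ and of the center.
\item $R=\bigoplus_\ba e(\ba)\C[[t_1,\dots,t_n]]$, where $\ba$ runs over the orderings of $\lambda$. We view its elements as formal functions of $a=\ba+t$.
\item $\K$ is the fraction field of $Z$, and $P_\K:=P\otimes_Z\K$. Thus $\cH_\K=R_\K\rtimes S_n$. Torsion always means $Z$-torsion.
\item $M$ is the completion of $S(X)^I$ at $\lambda$.
\end{itemize}
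\end{notation}

From now on multisegments have support $\lambda$, and we regard $L(\m)$ and $\nabla(\m)$ as $\cH$-modules. The module $S(X)^I$ is finitely generated by Lemma \ref{Orbits} below. Therefore $m^i(L(\m))=\dim\Ext^i_\cH(M,L(\m))$.

\subsection{Sheaves on the space of Langlands parameters}

\begin{notation}
Let $W=\bigoplus W_a$ be a graded complex vector space, where $\dim W_a$ is the multiplicity of $a$ in $\lambda$.
\begin{itemize}
\item $E:=\bigoplus_a\Hom(W_a,W_{a+1})$ and $\bG:=\prod_aGL(W_a)$. The orbits $j_\m:O_\m\hookrightarrow E$ are indexed by multisegments and have connected stabilizers.
\item $\cI_\m$ is the intersection complex of $\overline{O_\m}$, normalized to be $\C$ in degree $0$ on $O_\m$. We put $IC_\m:=\cI_\m[\dim O_\m]$.
\item $\widetilde E_\ba$ is the variety of pairs consisting of $x\in E$ and an $x$-stable complete graded flag whose successive quotients have degrees $a_1,\dots,a_n$. Let $\rho:\widetilde E=\bigsqcup\widetilde E_\ba\to E$ be the projection, and put $\cL:=\rho_*\C$.
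\item $\sH(K):=\prod_j\Hom^j_\bG(K,\cL)$ for $K\in D^b_\bG(E)$.
\item $K$ is \textbf{even} if its stalks have no odd cohomology.
\end{itemize}
\end{notation}

\begin{theorem} \label{Geom} $ $\\
(i) There is an isomorphism of algebras $\sH(\cL)\cong\cH$. Under it $\sH(\C_E)$, which is the completion of $H^*_\bG(\widetilde E)$, is the module $R$ with its tautological action.\\
(ii) Each $\cI_\m$ is a direct summand of $\cL$. It is even, and its stalk cohomology in degree $2k$ is of Hodge type $(k,k)$.\\
(iii) $\sH(\cI_\m)$ is the projective cover of $L(\m)$. For $x\in O_\m$ we have $H^*(\cL_x)\cong\nabla(\m)$.\\
(iv) $\sH(j_{\m!}\C)$ has a separated decreasing filtration whose quotients are sums of copies of the standard module of $\m$. The space $\Ext^i_\cH(\sH(j_{\m!}\C),\nabla(\n))$ is $\C$ if $i=0$ and $\m=\n$, and is zero otherwise.
\end{theorem}

This is the Kazhdan--Lusztig--Ginzburg theory for $GL_n$. See \cite[Chapter 8]{CG} and \cite{VV,Ka2,Sol} for (i)--(iii), and \cite{Ka1} for (iv). For the normalization in (i), note that by \cite{VV} the algebra $\sH(\cL)$ acts faithfully on $R$. It is generated over $R$ by the following operators:
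$$e(\ba)\frac{1-s_i}{t_i-t_{i+1}}\ \text{ if } a_i=a_{i+1},\qquad e(\ba)(t_i-t_{i+1})s_i\ \text{ if } a_i=a_{i+1}+1,\qquad e(\ba)s_i\ \text{ otherwise}.$$
The elements $D_i$ generate the same algebra over $R$.

Let $e_\m\in\cH$ be the projection onto a summand $\cI_\m$ of $\cL$. Then $e_\m\sH(K)=\prod_j\Hom^j_\bG(K,\cI_\m)$, and $\dim e_\m\Pi=[\Pi:L(\m)]$ for $\Pi$ of finite length.

\begin{lemma} \label{Even}
Let $K$ be even and let $x\in O_\m$. Then $\sH(K)$ has a finite filtration with quotients of the form $\sH(j_{\n!}\C)$, and $\Ext^i_\cH(\sH(K),\nabla(\m))=0$ for $i>0$. Moreover, the map
$$H^*(K_x)\to\Hom_\cH(\sH(K),\nabla(\m)),\qquad v\mapsto\big(f\mapsto f_x(v)\big),$$
is an isomorphism.
\end{lemma}

\begin{proof}
The equivariant cohomology of each orbit is even. So $j_\n^*K$ is a sum of even shifts of $\C$, and $K$ is an iterated extension of even shifts of the $j_{\n!}\C$. By Theorem \ref{Geom}(ii) and Verdier duality, each $\sH(j_{\n!}\C)$ lives in even degrees. Hence the long exact sequences break into short ones, and it suffices to treat $K=j_{\n!}\C$. This case is Theorem \ref{Geom}(iv), since $j_{\m!}\C\to\cI_\m$ is non-zero on the stalk at $x$.
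\end{proof}

\section{Main Results} \label{Main}
\setcounter{lemma}{0}

We now state the theorems and deduce them from the results of Sections \ref{Prod}--\ref{Comp}.

\begin{theorem} \label{Structure}
For every $\lambda$ there is an isomorphism of $\cH$-modules
$$M\cong\bigoplus_{\n,\n'}\sH(\cI_\n\otimes\cI_{\n'})^{\oplus d(\n)d(\n')}.$$
\end{theorem}

\begin{proof}
In subsection \ref{Borel} we define an $R$-submodule $M^\circ\subset M$. It generates $M$ over $\cH$ by Proposition \ref{Open}. Put $\cS:=\bigoplus_\n\cI_\n^{\oplus N^{n/2}d(\n)}$ and $\Gamma:=\sH(\cS)$. By Proposition \ref{Root} these multiplicities are integers, and there is an $S_n$-equivariant $R_\K$-linear isomorphism
$$M_\K^{\oplus N^n}\cong\Gamma_\K\otimes_{R_\K}\Gamma_\K$$
that takes $(M^\circ)^{\oplus N^n}$ onto $\Gamma\otimes_R\Gamma$. By Theorem \ref{Tensor}, the $\cH$-module generated by $\Gamma\otimes_R\Gamma$ is $\sH(\cS\otimes\cS)$. So we get a surjection $M^{\oplus N^n}\to\sH(\cS\otimes\cS)$. Let $M'$ be its kernel.

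By Lemma \ref{Even}, for each $\m$ we have an exact sequence
$$0\to\Hom_\cH(\sH(\cS\otimes\cS),\nabla(\m))\to\Hom_\cH(M,\nabla(\m))^{\oplus N^n}\to\Hom_\cH(M',\nabla(\m))\to0.$$
By the same lemma the first term has dimension $(\dim\Hom_\cH(\Gamma,\nabla(\m)))^2=N^nu(\m)^2$. By Proposition \ref{Bound} the second term has at most this dimension. Hence $M'$ has no irreducible quotient. It is finitely generated, so it is zero. The Krull--Schmidt theorem cancels the factor $N^n$.
\end{proof}

\begin{definition}
Regard $\cI_\n$ as a pure complex of Hodge modules of weight $0$. Put
$$c^i(\n,\n';\m):=\sum_k\big[\operatorname{gr}^W_{k-i}\,{}^pH^k(\cI_\n\otimes\cI_{\n'}):IC_\m\big],$$
where the multiplicities are those of the underlying perverse sheaves.
\end{definition}

\begin{theorem} \label{Formula}
For every irreducible Iwahori-spherical representation $L(\m)$ and every $i\geq0$,
$$m^i(L(\m))=\sum_{\n,\n'}d(\n)\,d(\n')\,c^i(\n,\n';\m).$$
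In particular, for $\m$ with integer endpoints, whether $m^i(L(\m))$ vanishes does not depend on $F$.
\end{theorem}

\begin{proof}
Combine Theorem \ref{Structure} with Proposition \ref{Weights} below. The last assertion follows from Lemma \ref{dPos}.
\end{proof}

Theorem \ref{Structure} and Lemma \ref{Even} also give the following.

\begin{corollary} \label{Standard}
Let $\Pi$ be the standard module of $\m$. Then $m^0(\Pi)=u(\m)^2$, and $m^i(\Pi)=0$ for $i>0$. Hence $\sum_i(-1)^im^i$ is the ring homomorphism that takes $\St(\Delta)$ to $u_{|\Delta|}^2$.
\end{corollary}

\begin{remark}
The corollary can be checked on the trivial representations. Their Euler characteristics have the generating function
$$\Big(\sum_ku_k^2(-t)^k\Big)^{-1}=\frac{(1+t)(1+(N-2)t+t^2)}{1-t}=1+Nt+(2N-1)t^2+2Nt^3+2Nt^4+\cdots.$$
The coefficients are the numbers of quadratic spaces of each dimension.
\end{remark}

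\begin{definition}
A multisegment $\m$ is \textbf{rigid} if the stabilizer of $x\in O_\m$ in $\bG$ has an open orbit on the conormal space to $O_\m$ at $x$.
\end{definition}

This is the condition of Geiss, Leclerc and Schr\"oer. It holds for generic representations and for ladder representations, see \cite{LM2}.

\begin{theorem} \label{RigidThm}
If $\m$ is rigid, then $L(\m)$ is distinguished.
\end{theorem}

\begin{proof}
By Proposition \ref{Rigid} below, $L(\m)$ is a quotient of some $\sH(\cI_\n\otimes\cI_{\n'})$ with $d(\n)d(\n')\neq0$. By Theorem \ref{Structure} it is a quotient of $M$.
\end{proof}

\begin{theorem} \label{Counter}
For every $F$, the representation $L(\m)$ of $GL_{81}(F)$ with
$$\m=[1,9]+[2,10]+[3,13]+[4,14]+[5,15]+[6,11]+[7,12]+[8,16]+[9,17]$$
has no non-zero functional invariant under an orthogonal group.
\end{theorem}

\begin{proof}
In the notation of subsection \ref{NonDist} we have $\m=\m_w$ with $w=(1,2,5,6,7,3,4,8,9)$. Label each vertex of the graph $\mathcal G(w)$ by the two values that it interchanges in $w$. Then
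$$12,\ 25,\ 56,\ 67,\ 78,\ 89,\ 48,\ 34,\ 23$$
is a cycle of length $9$. So $\mathcal G(w)$ is not bipartite, and Proposition \ref{Bipartite} applies.
\end{proof}

\section{Products of Hecke modules and tensor products of sheaves} \label{Prod}
\setcounter{lemma}{0}

\begin{definition}
Let $P_1,P_2$ be finitely generated projective $\cH$-modules. The diagonal action of $S_n$ makes $P_{1,\K}\otimes_{R_\K}P_{2,\K}$ a module over $\cH_\K=R_\K\rtimes S_n$. We denote by $P_1\circ P_2$ its $\cH$-submodule generated by $P_1\otimes_RP_2$.
\end{definition}

\begin{theorem} \label{Tensor}
Let $\cS_1,\cS_2$ be finite direct sums of complexes $\cI_\n$. Then $\sH(\cS_1)\circ\sH(\cS_2)\cong\sH(\cS_1\otimes\cS_2)$.
\end{theorem}

The cup product $\cL\otimes\cL\to\cL$ gives a natural $R$-linear map
$$\mu:\sH(K_1)\otimes_R\sH(K_2)\to\sH(K_1\otimes K_2).$$
The theorem is the conjunction of the next three lemmas, in which $K_j=\cS_j$.

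\begin{lemma}
The map $\mu_\K$ is an $S_n$-equivariant isomorphism.
\end{lemma}

\begin{proof}
The stabilizer of a non-zero point of $E$ has rank less than $n$. So $\sH(K)$ is torsion whenever the stalk of $K$ at $0$ vanishes. Hence a morphism $K_j\to K_j'$ that is an isomorphism at $0$ induces isomorphisms on the source and on the target of $\mu_\K$.

The restriction of $\cS_j$ to $0$ is even, so it is a sum of shifts of the skyscraper sheaf $\C_0$. The morphism $\C_E\to\C_0$ is also an isomorphism at $0$. Thus we may take $K_1=K_2=\C_E$. Then $\mu$ is the multiplication $R\otimes_RR\to R$.
\end{proof}

\begin{lemma}
The module $\sH(\cS_1\otimes\cS_2)$ is torsion-free.
\end{lemma}

\begin{proof}
Let $e$ be the idempotent of $L_{gen}$, which corresponds to $\C_E$. By Lemma \ref{Even} and Theorem \ref{Geom}(iv), our module has a separated filtration by sums of standard modules. These have socle $L_{gen}$. So $eP\neq0$ for every non-zero submodule $P$.

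It remains to see that $e\sH(\cS_1\otimes\cS_2)$ is torsion-free. It equals $\prod_j\Hom^j_\bG(\cS_1,\mathcal Hom(\cS_2,\C_E))$. By Verdier duality, $\mathcal Hom(\cS_2,\C_E)$ is a sum of shifts of the $\cI_\n$. So this $Z$-module is a direct summand of a sum of copies of $\cH$.
\end{proof}

\begin{lemma}
The image of $\mu$ generates $\sH(\cS_1\otimes\cS_2)$.
\end{lemma}

\begin{proof}
Let $x\in O_\m$ and let $0\neq v\in H^*(\cS_{1,x})\otimes H^*(\cS_{2,x})$. By Lemma \ref{Even} it suffices to find $f_j\in\sH(\cS_j)$ with $(f_{1,x}\cup f_{2,x})(v)\neq0$ in the ring $H^*(\rho^{-1}(x))=\nabla(\m)$.

Put $\ba=\ba(\m)$. A general point of the irreducible variety $\widetilde E_\ba$ is a quiver representation filtered by the indecomposables $\Delta_1,\dots,\Delta_r$, with $\Delta_1$ as a subobject. This filtration splits, because $\Ext^1(\Delta,\Delta')\neq0$ forces $\Delta'$ to begin after $\Delta$. So $\rho(\widetilde E_\ba)=\overline{O_\m}$. Consequently $e(\ba)\nabla(\n)=0$ for $\n>\m$, and $e(\ba)\nabla(\m)\subset L(\m)$. In particular $L(\m)$ contains the unit class $1_\ba$ of the fiber of $\widetilde E_\ba$ over $x$. This is a non-zero idempotent.

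Every non-zero homomorphism to $\nabla(\m)$ has $L(\m)$ in its image, and $e_\m\nabla(\m)$ is a line. So by Lemma \ref{Even} the map
$$e_\m\sH(\cS_j)\to\Hom_\C(H^*(\cS_{j,x}),e_\m\nabla(\m))$$
is onto. Apply an element of $\cH$ that takes this line to $\C1_\ba$. We see that for any functional $\ell_j$ on $H^*(\cS_{j,x})$ there is $f_j$ with $f_{j,x}=\ell_j(\cdot)1_\ba$. Now choose the $\ell_j$ so that $(\ell_1\otimes\ell_2)(v)\neq0$.
\end{proof}

\section{Harmonic analysis on the space of quadratic forms} \label{Harm}

\subsection{Borel orbits} \label{Borel} $ $\\
For an involution $w\in S_n$ put $X_w:=X\cap BwB^t$. These sets partition $X$. Each is a finite union of $B$-orbits of the same dimension, and each orbit contains a monomial matrix. The set $X^\circ$ that corresponds to $w=1$ is open. Let $P_i\supset B$ be the parabolic subgroup attached to $s_i$.

\begin{lemma} \label{Orbits}
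Let $x\in X_w$ be a monomial matrix.\\
(i) The orbit $B\cdot x$ contributes a cyclic $\C[z^{\pm1}]$-module to the orbit filtration of $S(X)^I$. This module has the quotient $\nu^a$ only if $a_i=a_{w(i)}+1$ for all $i<w(i)$.\\
(ii) Suppose that $w(i)>w(i+1)$. Then $\dim P_i\cdot x=\dim B\cdot x+1$, and the $B$-orbits in $P_i\cdot x\setminus X_w$ are open in $P_i\cdot x$. The set $\{gB\in P_i/B:g^{-1}\cdot x\in X_w\}$ is one point, unless $w(i)=i+1$. In that case it consists of two points. They are exchanged by the permutation matrix $s_i$, which fixes $x$.
\end{lemma}

\begin{proof}
(i) The involution $\theta(g)=x(g^t)^{-1}x^{-1}$ preserves $T$, so $B_x=T_xU_x$. The Jacquet module of $S(B\cdot x)$ is compactly induced from the character $\delta_B^{1/2}\delta_{B_x}^{-1}$ of $T_x$.

Let us compute this character. The positive roots $\beta$ with $\theta\beta<0$ contribute trivially to $\delta_B|_{T_x}$. A pair of positive roots $\beta\neq\theta\beta$ contributes equally to $\delta_B^{1/2}$ and to $\delta_{B_x}$. The $\theta$-fixed positive roots are the $t_i/t_{w(i)}$ with $i<w(i)$, and $\theta$ acts by $-1$ on their root spaces. So the character is $\prod_{i<w(i)}|t_i/t_{w(i)}|^{1/2}$ on $T_x=\{t:t_it_{w(i)}=1\text{ for all }i\}$. This gives (i).

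(ii) If $w(i)\neq i+1$, then $\ell(s_iws_i)=\ell(w)-2$, and $Bs_iB\cdot x\subset X_{s_iws_i}$ by the multiplication rule for Bruhat cells. If $w(i)=i+1$, then the block of $x$ in the positions $i,i+1$ is a hyperbolic plane. The two points are its isotropic lines.
\end{proof}

For a standard parabolic subgroup $P=LU_P$, the set $U_P\cdot(X\cap L)\cong U_P\times(X\cap L)$ is open in $X$. The map
$$f\mapsto\Big(x\mapsto\delta_P^{-1/4}(x)\int_{U_P}f(u\cdot x)\,du\Big)$$
identifies the Jacquet module of its Schwartz space with $S(X\cap L)$. These identifications are transitive in $P$.

\begin{notation}
Let $M^\circ\subset M$ be the completion of $S(X\cap T)^{T(\mathcal O)}$. Let $Y$ be the space of functions on $\cQ^n$. The Mellin transform of $f\in S(X\cap T)$ is the $Y$-valued function
$$\widehat f(a)(\epsilon):=\int_{x\in\epsilon}f(x)\prod_i|x_i|^{a_i/2}\,d^\times x,\qquad\epsilon\in\cQ^n.$$
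We use it to identify $M^\circ$ with $Y\otimes R$.
\end{notation}

By Lemma \ref{Orbits}(i), $M$ is finitely generated and $M_\K=M^\circ_\K$.

\begin{proposition} \label{Open}
For $\phi\in\Hom_G(S(X),\nabla(\m))$ let $\xi$ be the $B$-equivariant distribution $f\mapsto\phi(f)(1)$. Here $\nabla(\m)$ is embedded in the principal series of $\nu^{\ba(\m)}$. If $\phi\neq0$, then $\xi$ is non-zero on $M^\circ$. Consequently $M^\circ$ generates $M$.
\end{proposition}

\begin{proof}
Let $B\cdot x\subset X_w$ be an orbit of maximal dimension in $\supp\xi$, with $x$ monomial. We must show that $w=1$.

First we show that $w(i)<w(i+1)$ for every internal $i$. Assume that this fails for some $i$. The map $\phi$ corresponds to a $P_i$-equivariant map from $S(X)$ to an unramified twist of the Steinberg representation of $GL_2$. Its support is $P_i\cdot\supp\xi$. The orbit $P_i\cdot x$ has maximal dimension in this set, so it is open there. Restrict the map to this orbit and apply Frobenius reciprocity. We get a non-zero distribution $\eta$ on $P_i/B=\mathbb P^1$ that kills constants. It transforms under the stabilizer of $x$ by an unramified character times a modulus character.

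By the maximality of $B\cdot x$, the distribution $\eta$ is supported on the finite set of Lemma \ref{Orbits}(ii). So this set has two points, and $\eta$ is a multiple of the difference of their delta functions. Then $s_i$ acts on $\eta$ by $-1$. But the character above is trivial on $s_i$, which is a contradiction.

Thus $w$ is increasing on the positions of each $\Delta_j$. In particular it interchanges no two positions of the same segment. Assume $w\neq1$, and take the first $\Delta_j$ that has a position moved by $w$. This position goes to a later segment. Hence so does the last position $i$ of $\Delta_j$. Here $a_i$ is the initial point of $\Delta_j$, and $a_{w(i)}=a_i-1$ by Lemma \ref{Orbits}(i). This contradicts the ordering of the segments.

Finally, every irreducible $\cH$-module embeds in some $\nabla(\m)$. So $M/\cH M^\circ$ has no irreducible quotient, and it vanishes.
\end{proof}

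\subsection{The functional equation}

\begin{notation}
For a character $\chi$ of $\cQ$ put
$$r_\chi(\sigma):=q^\sigma|2|^{-\sigma}\,\frac{\gamma(\frac12+\sigma,\chi,\psi)}{\gamma(\frac12,\chi,\psi)}.$$
For $c\in\cQ$ and $1\leq i<n$ define operators on $Y$ by
$$(\tau_i(c)\varphi)(\epsilon):=\varphi(\dots,c\epsilon_i,c\epsilon_{i+1},\dots),\qquad \tau_i'(c):=(c,-\epsilon_i\epsilon_{i+1})\,\tau_i(c).$$
For a representation $\tau$ of $\cQ$, let $r(\tau,\sigma)$ be the operator that acts by $r_\chi(\sigma)$ on the $\chi$-eigenspace of $\tau$.
\end{notation}

Note that $\tau_i$ and $\tau_i'$ are commuting representations of $\cQ$. The poles of $r_\chi$ are simple and satisfy $q^{2\sigma}=q$. At $\sigma=\frac12$ the function $r_1$ has a pole, and the other $r_\chi$ are finite and non-zero.

\begin{theorem} \label{FE}
Put $\sigma_i:=(a_i-a_{i+1})/2$. Then $S_n$ acts on $M_\K=Y\otimes R_\K$ by
$$(s_if)(a)=r(\tau_i,\sigma_i)\,r(\tau_i',\sigma_i)\,f(s_ia).$$
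\end{theorem}

By transitivity of Jacquet modules we may assume that $n=2$. Write $\sigma=\sigma_1$ and $s=s_1$. Both sides are meromorphic, so we may also assume $|\re\sigma|<\frac12$.

For $\varphi\in Y$ put
$$p_{a,\varphi}(x):=|\det x|^{a_1/2+1/4}\,|x_{22}|^{-\sigma-1/2}\,\varphi(\det x/x_{22},\,x_{22}).$$
This function is locally integrable for the invariant measure $dx$ on $X$. It defines a $G$-map
$$\Phi_{a,\varphi}:S(X)\to\nu^{a_1}\times\nu^{a_2},\qquad\Phi_{a,\varphi}(f)(g)=\int_Xf(x)\,p_{a,\varphi}(g\cdot x)\,dx.$$
The corresponding functional on $S(X\cap T)$ is $f\mapsto\sum_\epsilon\widehat f(a)(\epsilon)\varphi(\epsilon)$. By Lemma \ref{Orbits}(i), every $G$-map $S(X)\to\nu^{a_1}\times\nu^{a_2}$ is of this form.

Let $u_b=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$, and let $Wh(h)=\int h(su_b)\psi(b)\,db$ be the Jacquet functional. The integral is taken over any sufficiently large ball. On $X^\circ$ the distribution $Wh\circ\Phi_{a,\varphi}$ is the function
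$$J_{a,\varphi}(x):=\int p_{a,\varphi}(su_b\cdot x)\,\psi(b)\,db.$$
For $e\in\cQ$ put $\chi_e:=(e,\cdot)$. Let $\varphi_{e,\chi}(\epsilon)$ equal $\chi(\epsilon_2)$ if $-\epsilon_1\epsilon_2=e$, and $0$ otherwise. These functions form a real orthogonal basis of $Y$. On $\varphi_{e,\chi}$ the representation $\tau_1$ acts by $\chi$, and $\tau_1'$ acts by $\chi\chi_e$.

The theorem will be deduced from the next lemma.

\begin{lemma} \label{Bessel}
The map $\varphi\mapsto J_{a,\varphi}$ is injective. For $\varphi=\varphi_{e,\chi}$ we have
$$J_{a,\varphi}=q^{-2\sigma}\,r_\chi(\sigma)\,r_{\chi\chi_e}(\sigma)\,J_{sa,\varphi}.$$
\end{lemma}

\begin{proof}
Suppose $J_{a,\varphi}=0$. Translating $x$ by $T$, we see that the Fourier transform of $b\mapsto p_{a,\varphi}(su_b\cdot x)$ is supported at $0$. So this function is constant. It tends to zero at infinity, and hence $\varphi=0$.

By $U$-equivariance it suffices to prove the identity at $x=\operatorname{diag}(x_1,x_2)$ with $-x_1x_2\in e$. There
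$$J_{a,\varphi}(x)=|\det x|^{a_1/2+1/4}\int\chi(x_1+b^2x_2)\,|x_1+b^2x_2|^{-\sigma-1/2}\,\psi(b)\,db.$$
We use the formulas of Tate and Weil,
$$\chi(y)|y|^{-\sigma-1/2}=\gamma(\tfrac12+\sigma,\chi,\psi)\int\chi(c)|c|^{\sigma-1/2}\psi(-cy)\,dc,\qquad\int\psi(yb^2)\,db=\omega(y)|2y|^{-1/2}.$$
Here $\omega$ is the Weil index. It is a function on $\cQ$ with $\omega(yy')\omega(1)=(y,y')\omega(y)\omega(y')$.

Insert the first formula with $y=x_1+b^2x_2$. Its truncations are $O(|y|^{-\re\sigma-1/2})$ uniformly, so we may exchange the integrals. The integral of $\psi(b-cx_2b^2)$ over a large ball vanishes if the critical point $1/(2cx_2)$ lies outside the ball. Otherwise it is given by the second formula after completing the square. We obtain
\begin{equation} \label{Kloos}
J_{a,\varphi}(x)=\frac{|\det x|^{a_1/2+1/4}}{|2x_2|^{1/2}}\,\gamma(\tfrac12+\sigma,\chi,\psi)\int\chi(c)|c|^\sigma\,\omega(-cx_2)\,\psi\Big(\frac1{4cx_2}-cx_1\Big)\frac{dc}{|c|},
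\end{equation}
where the integral is taken over any sufficiently large annulus.

The substitution $c\mapsto-1/(4x_1x_2c)$ preserves the argument of $\psi$. It replaces $|c|^\sigma$ by $|4\det x|^{-\sigma}|c|^{-\sigma}$. It multiplies $\chi(c)\omega(-cx_2)$ by $\chi_e(cx_2)$ and by a constant that depends only on $e$ and $\chi$. So the new integral is the one in \eqref{Kloos} for $sa$ and $\varphi_{e,\chi\chi_e}$.

Since $(x_1+b^2x_2)/x_2$ is a norm from $F(\sqrt e)$, we have $\chi_e(x_2)J_{sa,\varphi_{e,\chi\chi_e}}(x)=J_{sa,\varphi}(x)$. Also $\gamma(\frac12-\sigma,\chi\chi_e,\psi)^{-1}=\chi\chi_e(-1)\gamma(\frac12+\sigma,\chi\chi_e,\psi)$. This proves the identity up to a factor independent of $a$ and $x$. Setting $\sigma=0$ and using injectivity shows that the factor is $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{FE}]
Let $a$ be general. Let $\mathcal M:\nu^{a_1}\times\nu^{a_2}\to\nu^{a_2}\times\nu^{a_1}$ be the isomorphism with $Wh\circ\mathcal M=Wh$. We have $\mathcal M\Phi_{a,\varphi}=\Phi_{sa,\varphi'}$ for some $\varphi'$. For $\varphi=\varphi_{e,\chi}$, Lemma \ref{Bessel} gives $\varphi'=q^{-2\sigma}r_\chi(\sigma)r_{\chi\chi_e}(\sigma)\varphi$.

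Both $\mathcal M$ and the transpose of $s=1-c_1^{-1}D_1$ give morphisms of functors
$$\Hom_G(\cdot,\nu^{a_1}\times\nu^{a_2})\to\Hom_G(\cdot,\nu^{a_2}\times\nu^{a_1}).$$
They are proportional by Schur's lemma. We compare them on the spherical vector $h$ with $h(1)=1$. Since $Wh(h)=1-q^{-1}z_1/z_2$, the first gives
$$(\mathcal Mh)(1)=\frac{z_1}{z_2}\cdot\frac{qz_2-z_1}{qz_1-z_2}.$$
The second gives $1-(q+1)/c_1=(qz_2-z_1)/(qz_1-z_2)$. So the transpose of $s$ is $q^{2\sigma}\mathcal M$, and the theorem follows.
\end{proof}

\subsection{The square root} $ $\\
Put $(A_i,B_i):=(\tau_i,\tau_i')$ for odd $i$, and $(A_i,B_i):=(\tau_i',\tau_i)$ for even $i$. Let $\cA$ be the algebra generated by representations $\alpha_1,\dots,\alpha_{n-1}$ of $\cQ$ with the relations
$$\alpha_i(c)\alpha_{i+1}(c')=(c,c')\,\alpha_{i+1}(c')\alpha_i(c),\qquad[\alpha_i(c),\alpha_j(c')]=0\ \text{ for }|i-j|>1.$$
It is a twisted group algebra of $\cQ^{n-1}$, of the kind used in \cite{GJ}. In particular it is semisimple. Let $\operatorname{tr}$ be the trace on $\cA$ that equals $1$ on the unit and $0$ on the other basis monomials.

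\begin{lemma} \label{Split}
The families $(A_i)$ and $(B_i)$ define commuting actions of $\cA$ on $Y$. The character of the resulting $\cA\otimes\cA$-module is $N^n\operatorname{tr}\otimes\operatorname{tr}$. Hence this module is faithful, and $Y^{\oplus N^n}\cong Y\otimes Y$, where $\cA$ acts on each factor on the right through $(A_i)$.
\end{lemma}

\begin{proof}
The $\tau_i$ commute with each other, and so do the $\tau_i'$. The commutator of $\tau_i(c)$ and $\tau_j'(c')$ is $(c,c')$ if $|i-j|=1$, and $1$ otherwise. This gives the first assertion.

The operator $\prod_iA_i(c_i)\prod_iB_i(c_i')$ is a translation of $\cQ^n$ composed with multiplication by a function. The translation is non-trivial unless $c_i=c_i'$ for all $i$. In that case the operator is multiplication by $\pm\prod_i(c_i,\epsilon_i\epsilon_{i+1})$. This character of $\cQ^n$ is non-trivial unless all $c_i=1$. So every basis monomial other than $1$ has trace zero.
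\end{proof}

Let $p_i\in\cA$ be the projection onto the invariants of $\alpha_i$. In any unitary $\cA$-module, the orthogonal projection onto the common kernel of the $p_i$ with $i$ internal for $\m$ is given by an element $p_\m\in\cA$.

\begin{lemma} \label{JW}
We have $\operatorname{tr}(p_\m)=N^{-n/2}u(\m)$.
\end{lemma}

\begin{proof}
The Hilbert symbol is non-degenerate, so $p_ip_{i\pm1}p_i=N^{-1}p_i$. Also $\operatorname{tr}(yp_i)=N^{-1}\operatorname{tr}(y)$ when $y$ involves only $\alpha_1,\dots,\alpha_{i-1}$. Thus the $p_i$ are Jones projections with a Markov trace and index $N\geq4$. Let $f_k$ be the trace of the projection onto the common kernel of $k-1$ consecutive ones. By \cite[\S4.2]{Jon} we have $f_0=f_1=1$ and $f_{k+1}=f_k-N^{-1}f_{k-1}$. So $f_k=N^{-k/2}u_k$. The trace is multiplicative over the segments.
\end{proof}

\begin{proposition} \label{Root}
The formula $(s_if)(a)=r(A_i,\sigma_i)f(s_ia)$ makes $\Gamma:=Y\otimes R$ an $\cH$-module. It is projective, and $\dim\Hom_\cH(\Gamma,L(\n))=N^{n/2}d(\n)$. There is an $S_n$-equivariant $R_\K$-linear isomorphism $M_\K^{\oplus N^n}\cong\Gamma_\K\otimes_{R_\K}\Gamma_\K$ that takes $(M^\circ)^{\oplus N^n}$ onto $\Gamma\otimes_R\Gamma$.
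\end{proposition}

\begin{proof} $ $\\
Step 1. The formula defines an action of $S_n$ on $\Gamma_\K$.\\
A word in the $s_i$ that represents $1\in S_n$ acts by a meromorphic $\cA$-valued function $C(a)$. By Theorem \ref{FE} the same word acts on $M_\K$ by $C\otimes C$. So $C\otimes C=1$ by faithfulness, and $C=\pm1$. Since $r_\chi(0)=1$, we have $C(0)=1$. Hence $C=1$. The last assertion of the proposition now follows from Theorem \ref{FE} and Lemma \ref{Split}.\\\\
Step 2. $\Gamma$ is stable under $D_i=c_i(1-s_i)$.\\
We check the component $e(\ba)$. If $a_i=a_{i+1}$, then $r(A_i,0)=1$. So $(1-s_i)f$ is divisible by $t_i-t_{i+1}$, which cancels the pole of $c_i$. Otherwise $c_i$ is regular, and it vanishes at the poles of $r(A_i,\sigma_i)$, which are simple.\\\\
Step 3. $\Gamma$ is projective.\\
The ring $Z$ is a power series ring in $n$ variables $y_1,\dots,y_n$, and $\Gamma$ is free over it. Let $L$ be irreducible, so that the $y_j$ kill $L$. Dividing by the $y_j$ one at a time gives an embedding
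$$\Ext^1_\cH(\Gamma,L)\hookrightarrow\Ext^{n+1}_\cH(\Gamma/(y_1,\dots,y_n)\Gamma,L).$$
The right hand side vanishes, because the category of smooth representations of $G$ has homological dimension $n$ \cite{SS}.\\\\
Step 4. The multiplicities.\\
Put $\ba=\ba(\m)$. By Frobenius reciprocity, $\Hom_\cH(\Gamma,\nabla(\m))$ is the space of functionals on $e(\ba)\Gamma/(t)=Y$ that kill the image of $D_i\Gamma$ for all internal $i$. For such $i$ we have $\sigma_i=\frac12$ at $\ba$, and $c_i$ has a simple zero there. So this image is $p_iY$. By Lemma \ref{JW} the space has dimension
$$N^n\operatorname{tr}(p_\m)=N^{n/2}u(\m)=N^{n/2}d(\nabla(\m)).$$
The functor $\Hom_\cH(\Gamma,\cdot)$ is exact, and the $\nabla(\m)$ span the Grothendieck group. So the same formula holds for $L(\n)$.
\end{proof}

\begin{proposition} \label{Bound}
We have $\dim\Hom_\cH(M,\nabla(\m))\leq u(\m)^2$.
\end{proposition}

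\begin{proof}
Put $\ba=\ba(\m)$. A homomorphism gives a functional $\xi$ on $M$ of weight $\nu^\ba$ that kills $D_iM$ for all internal $i$. By Proposition \ref{Open} it is determined by the induced functional on $e(\ba)M^\circ/(t)=Y$.

Let $i$ be internal. Let $v\in Y$ be an eigenvector of $(A_i,B_i)$ with characters $(\chi,\chi')$, at least one of which is trivial. Then $r_\chi r_{\chi'}$ has a pole of order $k\in\{1,2\}$ at $\frac12$. Take $f=(t_i-t_{i+1})^{k-1}v\in e(s_i\ba)M^\circ$. By Theorem \ref{FE}, the element $e(\ba)D_if$ is $v$ times a unit in $M_\K$.

This equality already holds in $M$. Indeed, both sides lie in the submodule that comes from $S(X\cap L)$, where $L$ is the Levi subgroup of $P_i$. So it suffices to see that the component $e(\ba)$ of this submodule is torsion-free. By Lemma \ref{Orbits}(i) for $GL_2$, it is an extension of $\C[[t]]/(t_i-t_{i+1})$ by the free module $e(\ba)M^\circ$. Such an extension is either split or has no torsion at the generic point of $t_i=t_{i+1}$. In the second case it has no torsion at all, since its torsion embeds in $\C[[t]]/(t_i-t_{i+1})$. It is not split, because for $\chi=\chi'=1$ the element $e(\ba)D_ie(s_i\ba)v$ has a pole.

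Hence $\xi(v)=0$. So $\xi$ kills $(p_i\otimes1)Y$ and $(1\otimes p_i)Y$ for all internal $i$. By Lemmas \ref{Split} and \ref{JW}, such functionals form a space of dimension $N^n\operatorname{tr}(p_\m)^2=u(\m)^2$.
\end{proof}

\section{Computation of multiplicities} \label{Comp}

\subsection{Weights} $ $\\
The following argument is the usual construction of a weight complex. Compare \cite[\S2]{Ka1}.

\begin{proposition} \label{Weights}
We have $\dim\Ext^i_\cH(\sH(\cI_\n\otimes\cI_{\n'}),L(\m))=c^i(\n,\n';\m)$.
\end{proposition}

\begin{proof}
We use equivariant mixed Hodge modules \cite{Sai} with rational coefficients, defined through finite-dimensional approximations of $B\bG$. Call a complex \emph{very pure} if it is even and its stalk cohomology in degree $2k$ is of type $(k,k)$. By Theorem \ref{Geom}(ii), the complex $K^0:=\cI_\n\otimes\cI_{\n'}$ is very pure.

Let $K^i$ be very pure. The filtration of Lemma \ref{Even} shows that $\Hom^{2k}_\bG(K^i,\cI_\m)$ is of type $(k,k)$. So each of its elements lifts to a morphism $K^i\to\cI_\m[2k](k)$ of Hodge modules. Choose a morphism $K^i\to P^i$ to a sum of such objects for which $\sH(P^i)\to\sH(K^i)$ is a projective cover. By Lemma \ref{Even} this morphism is injective on stalk cohomology. Hence its cone $K^{i+1}$ is very pure, and $\sH(K^{i+1})$ is the kernel of the cover.

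Thus $\sH(P^\bullet)$ is the minimal projective resolution of $\sH(K^0)$. It is finite, since $\cH$ has finite global dimension. So $K^i=0$ for large $i$, by Lemma \ref{Even}. The triangles give a spectral sequence
$$E_1^{i,k}={}^pH^k(P^i)\Rightarrow{}^pH^{i+k}(K^0).$$
The first differential vanishes by minimality. The others vanish because $E_1^{i,k}$ is pure of weight $k$. So $c^i(\n,\n';\m)$ is the number of shifts of $\cI_\m$ among the summands of $P^i$. This number is the dimension of the $\Ext$ group.
\end{proof}

\subsection{Rigid representations} $ $\\
Consider the variety of pairs $(x,W')$, where $x\in E$ and $W'\subset W$ is an $x$-stable graded subspace. Let $\cS_0$ be the direct image to $E$ of the constant sheaf on this variety.

\begin{lemma} \label{Grass}
The complex $\cS_0$ is a sum of even shifts of complexes $\cI_\n$ with $d(\n)\neq0$. For odd $p$, the total multiplicity of $\cI_\n$ is $d(\n)$.
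\end{lemma}

\begin{proof}
Fix the graded dimension of $W'$. Let $\ba$ list the degrees of $W'$ and then those of $W/W'$, each by decreasing real part. Then $\widetilde E_\ba$ is a bundle of flag varieties over the corresponding component of our variety. So $\cS_0$ is a sum of direct summands of $\cL$.

Let $x\in O_\m$. The torus that scales the segments of $\m$ has $\prod_j(|\Delta_j|+1)$ fixed points in the fiber over $x$. Since $\cS_0$ is even, this number is $\dim H^*(\cS_{0,x})$. It is also $u(\m)$ for $N=4$. By Lemma \ref{Even}, the multiplicity of $\cI_\n$ is therefore $d(\n)$ for $N=4$. Now apply Lemma \ref{dPos}.
\end{proof}

In particular, for odd $p$ Theorem \ref{Structure} reads $M\cong\sH(\cS_0\otimes\cS_0)$.

\begin{proposition} \label{Rigid}
If $\m$ is rigid, then $L(\m)$ is a quotient of $\sH(\cS_0\otimes\cS_0)$. Hence it is a quotient of some $\sH(\cI_\n\otimes\cI_{\n'})$ with $d(\n)d(\n')\neq0$.
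\end{proposition}

\begin{proof}
Let $x\in O_\m$. Let $\zeta\in E^*=\bigoplus_a\Hom(W_{a+1},W_a)$ be a conormal vector at $x$ whose $\bG_x$-orbit is open in the conormal space.\\\\
Step 1. There is $s\in\bG_x$ with $s^2=1$ and $s\zeta=-\zeta$.\\
The open orbit is stable under scaling. So some cocharacter of $\bG_x$ acts on $\zeta$ with a weight $k>0$. Let $s$ act by $(-1)^{\lfloor j/k\rfloor}$ on the subspace of $W$ of weight $j$. We denote the eigenspaces of $s$ by superscripts $\pm$.\\\\
Step 2. Construction of a map to $\nabla(\m)$.\\
The complex $K:=\cS_0\otimes\cS_0$ is the direct image of the constant sheaf on the variety $\mathcal Z$ of triples $(x',W',W'')$ with $W'$ and $W''$ stable under $x'$. The open subset where $W=W'\oplus W''$ is smooth. Let $\Sigma$ be a small $s$-stable ball around $x$ in an $s$-stable affine subspace complementary to $T_xO_\m$. Then $\Sigma$ is transversal to all orbits and meets $\overline{O_\m}$ only in $x$.

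The map $x'\mapsto(x',W^+,W^-)$ embeds the fixed locus $\Sigma^s$ as a closed submanifold of $\mathcal Z|_\Sigma$. It lies in the smooth locus. Let $c$ be its codimension. Its Thom class gives a morphism $\iota:\C_{\Sigma^s}\to K|_\Sigma[2c]$. Composing with $\iota$ and forgetting supports, we get an $\cH$-linear map
$$\vartheta:\sH(K)\to H^*_{\Sigma^s}(\Sigma,\cL)\to H^*(\cL_x)=\nabla(\m).$$
Step 3. $\vartheta$ is non-zero on $e_\m\sH(K)$.\\
Since $\cI_\m|_\Sigma=\C_x$, on this subspace $\vartheta(f)=f_x(v)$, where $v=\iota_x(1)\in H^{2c}(\mathcal Z_x)$. By Lemma \ref{Even} it suffices to show that $v\neq0$.

Put $\g=\operatorname{Lie}\bG$. The tangent space to $\mathcal Z$ at $z=(x,W^+,W^-)$ is $\g^-\oplus E^+$. It maps to $E$ by $(y,y')\mapsto[y,x]+y'$. So the tangent space to $\mathcal Z|_\Sigma$ at $z$ is $\g_x^-\oplus T_x\Sigma^s$. Hence the closure of $\bG_xz$ in the projective variety $\mathcal Z_x$ has dimension $c$. It meets $\Sigma^s$ only at $z$, and transversally. So its fundamental class pairs with $v$ to $1$.\\\\
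Step 4. $\vartheta$ is zero on $e_\n\sH(K)$ for $\n\neq\m$.\\
The complex $\cF:=IC_\n|_\Sigma[-\dim O_\m]$ is perverse, and its stalk at $x$ lives in negative degrees. The covector $\zeta$ is conormal to $\Sigma^s$, since $s\zeta=-\zeta$. By \cite[Theorem 4.3.2]{KS}, the map $H^j_{\Sigma^s}(\Sigma,\cF)\to H^j(\cF_x)$ factors through the stalk at $(x,\zeta)$ of $H^j(\mu_{\Sigma^s}\cF)$. Here $\mu_{\Sigma^s}$ denotes microlocalization. It remains to show that this stalk vanishes for $j<0$.

Let $l$ be the codimension of $\Sigma^s$ in $\Sigma$. The complex $\mu_{\Sigma^s}\cF[l]$ is perverse \cite[Proposition 10.3.19]{KS}. It is supported in $SS(\cF)\cap T^*_{\Sigma^s}\Sigma$ \cite[Corollary 5.4.10]{KS}.

The $\bG$-orbit of $(x,\zeta)$ is dense in the conormal bundle of $O_\m$. So $(x,\zeta)$ lies in the closure of the conormal bundle of no other orbit. By transversality, near $(x,\zeta)$ the set $SS(\cF)$ is contained in $T_x^*\Sigma$. Hence near this point the support of our perverse sheaf lies in one fiber of $T^*_{\Sigma^s}\Sigma$, which has dimension $l$. A perverse sheaf with support of dimension at most $l$ has no cohomology in degrees below $-l$. This is the required vanishing.

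By Steps 3 and 4, the image of $\vartheta$ is $L(\m)$. The second assertion follows from Lemma \ref{Grass}.
\end{proof}

\subsection{Representations without orthogonal periods} \label{NonDist}

\begin{notation}
For $w\in S_k$ put $\m_w:=\sum_{i=1}^k[i,k-1+w(i)]$, so that $n=k^2$. Let $\mathcal G(w)$ be the graph whose vertices are the elements $z>w$ of the form $ws_i$ or $s_iw$. Its edges are the pairs of vertices of the form $\{ws_i,ws_{i+1}\}$ or $\{s_iw,s_{i+1}w\}$.
\end{notation}

The multisegments $\n\geq\m_w$ are the $\m_y$ with $y\geq w$ in the Bruhat order. Moreover $[\nabla(\m_w):L(\m_y)]=P_{w,y}(1)$, where $P_{w,y}$ is the Kazhdan--Lusztig polynomial. See \cite{Hen} or \cite[\S10]{LM2}.

\begin{proposition} \label{Bipartite}
If $L(\m_w)$ is distinguished, then $\mathcal G(w)$ is bipartite.
\end{proposition}

The proof uses a lemma on the numbers $d(\m_y)$. Call a vertex $z$ \textbf{active} for $y$ if $P_{w,y}(1)\neq P_{z,y}(1)$.

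\begin{lemma} \label{Active}
If $d(\m_y)\neq0$, then no two adjacent vertices are active for $y$.
\end{lemma}

\begin{proof}
Recall that $P_{w,y}=P_{ws_i,y}$ if $ys_i<y$, and likewise on the left. So if two adjacent vertices are active, then $y$ has an increasing subsequence of length $3$. Then $\m_y=\m'+\m''$, where $\m'=\sum_{j=1}^3[a_j,b_j]$ and $a_1<a_2<a_3\leq b_1<b_2<b_3$. By the determinantal formula for ladders \cite{LM1},
$$d(\m')=\det(u_{b_j-a_i+1})_{1\leq i,j\leq3}.$$
This is zero, because the $u_k$ satisfy a linear recurrence of order $2$. So $d(L(\m')\times L(\m''))=0$. Hence $d(\m_y)=0$, by Proposition \ref{Zel}(ii) and Lemma \ref{dPos}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Bipartite}]
We write $\cI_y$ for $\cI_{\m_y}$, and $K_z$ for the stalk cohomology of $K$ at a point of $O_{\m_z}$. For a vertex $z$, restriction to a nearby point of $O_{\m_z}$ gives maps $g_z:K_w\to K_z$. They are natural in $K$ and compatible with tensor products.

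For $K=\cL$ we get an $\cH$-linear map $\nabla(\m_w)\to\nabla(\m_z)$. It is non-zero on the summand $\C_E$ of $\cL$, so it is onto by Proposition \ref{Zel}(iii). Hence $g_z:\cI_{y,w}\to\cI_{y,z}$ is onto for all $y$. It is bijective if $z$ is not active for $y$.

Suppose that $L(\m_w)$ is distinguished. By Theorem \ref{Structure} there is a non-zero map
$$\sH(\cI_y\otimes\cI_{y'})\to L(\m_w)\subset\nabla(\m_w)$$
with $d(\m_y)d(\m_{y'})\neq0$. By Lemma \ref{Even} it is given by a non-zero $v\in\cI_{y,w}\otimes\cI_{y',w}$. Its composition with $g_z$ is zero, because $L(\m_w)$ does not occur in $\nabla(\m_z)$. By Lemma \ref{Even} again, $(g_z\otimes g_z)(v)=0$.

Therefore every vertex is active for $y$ or for $y'$. By Lemma \ref{Active}, the vertex set is a union of two independent sets.
\end{proof}

\end{document}
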